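\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{obs}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}

\title[Conjugate curves with cyclic and infinite groups]{Conjugate irreducible plane curves with cyclic and infinite fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field containing $\sqrt{-1}$, and let $\cS$ be any set of embeddings $K\to\CC$ stable under complex conjugation. We construct an irreducible plane curve over $K$ whose complement has a finite cyclic fundamental group for the embeddings in $\cS$, and a fundamental group containing a non-abelian free group for all the others.

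Hence the only automorphisms of $\overline{\QQ}$ that preserve the commutativity of plane curve groups are the identity and complex conjugation. Likewise, over every number field, the archimedean places at which a smooth projective surface is simply connected can be prescribed.
\end{abstract}

\maketitle

\section*{Introduction}

The first question about the group $\pi_1(\PP^2\setminus\cC)$ of a plane curve is whether it is abelian. For an irreducible curve of degree $d$, this means that it is $\ZZ/d$. The question has an algebraic version, which concerns finite covers, and a topological one. For nodal curves they were settled by Fulton~\cite{Fu} and Deligne~\cite{De}, respectively. The algebraic version is invariant under Galois conjugation. We show that the topological one obeys no such constraint, apart from the one imposed by complex conjugation.

Serre~\cite{Se} found the first conjugate varieties with different fundamental groups. Conjugate plane curves with different embedded topology are called \emph{arithmetic Zariski pairs}; see \cite{ACC,Sh} for early examples. Eyral and Oka~\cite{EO} proposed two conjugate irreducible sextics as candidates for having different groups. Artal and Cogolludo~\cite{AC}, whose paper is our starting point, proved that those two groups are isomorphic. Conjugate curves with different groups were then found among line arrangements~\cite{ACGM}.

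Several later results measure how large this phenomenon is. Every automorphism of $\overline{\QQ}$ other than the identity and the conjugates of complex conjugation changes the fundamental group of some projective surface~\cite{BCG}; see also~\cite{GJ}. L\"onne and Penegini~\cite{LP} used branch curves of such surfaces to obtain a faithful Galois action on equisingular families of plane curves. The surfaces involved are isogenous to products, so all their conjugates have infinite fundamental groups, and all the branch curves have non-abelian groups. In another direction, Toledo~\cite{To} found projective groups that are not residually finite. Hu and Wu~\cite{HW} have recently found infinite ones with no non-trivial finite quotient.

Call a set $\cS$ of complex embeddings of a number field $K$ \emph{symmetric} if it is stable under complex conjugation. Our main result, Theorem~\ref{thm-main}, is the following: \emph{if $\sqrt{-1}\in K$ and $\cS$ is symmetric, there is an irreducible plane curve $\cC$ over $K$ such that $\pi_1(\PP^2\setminus\cC^\sigma)$ is cyclic for $\sigma\in\cS$ and contains a non-abelian free group for $\sigma\notin\cS$}. In particular, it gives irreducible arithmetic Zariski pairs in which one group is finite cyclic and the other is infinite.

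Our curves are quadruple sections of ruled surfaces. Their singular fibers are the vertices of a triangulation of the base, as in Degtyarev's theory of trigonal curves~\cite{Dg}. We modify a few of these fibers. If suitable modified fibers are adjacent, two coprime powers of a meridian become central and the group is cyclic. If they are far apart, non-positive curvature shows that the group is infinite. This step builds on Panov's work on polyhedral K\"ahler metrics~\cite{Pa2}. Finally, a variant of Belyi's algorithm decides, for each embedding separately, which case occurs.

Section~\ref{sec-con} contains the construction of the curves. Their groups are studied in Section~\ref{sec-group}, where Proposition~\ref{prop-cyclic} treats the adjacent case and Theorem~\ref{thm-infinite} the distant one. In Section~\ref{sec-galois} we prove Theorem~\ref{thm-main}, and we deduce the statements on arbitrary number fields and projective surfaces in Theorem~\ref{thm-all}.

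\section{Construction of the curves}\label{sec-con}

\subsection{Tetragonal curves and triangulations}
\mbox{}

A \emph{tetragonal curve} is a reduced curve $D$ in a geometrically ruled surface $Y\to B=\PP^1$ that contains no fiber and has intersection number $4$ with the fibers. We write $G(D)=\pi_1(Y\setminus D)$, and $\tilde D$ for the normalization. A fiber is \emph{regular} if it meets $D$ in four points, and \emph{singular} otherwise. Let $U\subset Y$ be the complement of $D$ and the singular fibers.

A fiber has \emph{type $k$} if it meets $D$ transversally at two points, called \emph{simple}, and at a third point where $D$ has a local equation $y^2=x^k$. Here $x$ is a local coordinate on $B$.

Let $B^\circ\subset B$ be the set of regular fibers. Ordering the four points defines an $S_4$-cover $\hat B^\circ\to B^\circ$ with a cross-ratio function $\lambda:\hat B^\circ\to\CC\setminus\{0,1\}$. We call $D$ \emph{modular} if each singular fiber has some type $k\geq4$ and $\lambda$ is a finite unramified cover.

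If $D$ is modular, the fibers with real cross-ratio form the open edges of a triangulation $T$ of $B$. Its vertices are the singular fibers, and a fiber of type $k$ is a vertex of degree $k$. At each end of an edge two of the four points collide. The two colliding pairs have exactly one point in common, because $\lambda$ tends to different elements of $\{0,1,\infty\}$ at the two ends.

The map $\tilde D\to B$ is branched exactly over the vertices of odd degree, with transpositions as local monodromies. Let $\tilde T$ be the pull-back of $T$ to $\tilde D$. A triangulation with all degrees at least $4$ is \emph{flag} if it has no loops or double edges and every cycle of length $3$ bounds a face.

\begin{dfn}
A modular curve $D$ is \emph{admissible} if it is irreducible, $\tilde D$ has genus at least $2$, and $T$ and $\tilde T$ are flag.
\end{dfn}

\begin{lema}\label{lem-flag}
Let $T'$ be a cover of a flag triangulation, branched over a set $Z$ of vertices. Assume that the vertices over $Z$ span no double edge, and no cycle of length $3$ other than boundaries of faces. Then $T'$ is flag.
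\end{lema}

\begin{proof}
There are no loops. The cover is a local homeomorphism at a vertex $v$ not over $Z$, so no double edge ends at $v$. For the same reason, the two edges at $v$ of a cycle of length $3$ are sides of a face. The third side of that face belongs to the cycle, since there are no double edges.
\end{proof}

\subsection{A curve with twelve singular fibers}
\mbox{}

Put $\delta(s)=(s-3)^3(s+5)$. Let $D_0\subset\PP^1\times\PP^1$, ruled by $x$, be the curve
\[
x=\frac{(s^2-2s+5)^2}{\delta(s)},\qquad y=s^2 .
\]
Expanding gives
\[
x-1=\frac{32(s^2-4s+5)}{\delta(s)},\qquad
x+\frac5{27}=\frac{32s^2(s^2-4s+9)}{27\,\delta(s)},
\]
\[
x(s)-x(-s)=\frac{-1024\,s^3}{\delta(s)\delta(-s)} .
\]
The last function vanishes only at $s=0$ and $s=\infty$, to orders $3$ and $5$. The other formulas display all the ramification of $x(s)$. Hence $D_0$ has four singular fibers:
\begin{itemize}
\item over $a=0$, a fiber with two simple tangencies, at $y=-3\pm4\sqrt{-1}$;
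\item over $b=-5/27$, a fiber of type $3$;
\item over $c=1$, a fiber of type $5$;
\item over $\infty$, an ordinary inflectional tangent.
\end{itemize}

Pull back $D_0$ by the Galois cover of degree $6$
\begin{equation}\label{eq-cover}
x=-\frac{5u^2(u-1)^2}{4(u^2-u+1)^3}.
\end{equation}
It has double points $u=0,1,\infty$ over $a$, double points $u=-1,\frac12,2$ over $b$, and two triple points over $\infty$. The preimage of $[b,a]$ is the real circle.

Recall that an \emph{elementary transformation} blows up a point and contracts the strict transform of its fiber. In each of the two fibers over $x=\infty$, the pulled-back curve has an ordinary triple point. An elementary transformation there makes the fiber regular. In each of the three fibers over $a$ it has two nodes. An elementary transformation at the node $y=-3+4\sqrt{-1}$ gives a fiber of type $4$.

Call the resulting curve $D_1$. It is defined over $\QQ(\sqrt{-1})$, and what follows holds for either choice of the square root. It has three fibers of type $4$, three of type $6$ and six of type $5$.

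\begin{prop}\label{prop-seed}
The curve $D_1$ is modular and its triangulation $T_1$ is flag. Moreover:
\begin{enumerate}
\item The vertices $0$ and $\frac12$ are adjacent, and $\infty$ is adjacent to neither.
\item The vertices of odd degree span two disjoint faces. For each of these faces, the transpositions at its three corners are the edges of a tree on the four sheets over the face.
\end{enumerate}
\end{prop}

\begin{proof}
Let $j(x)$ be the $j$-invariant of the four points of $D_0$ over $x$, normalized to be $0$ for equianharmonic quadruples and $1$ for harmonic ones. Its poles are $a,b,c$, of orders $2,3,5$, and $j(\infty)=0$. At a regular fiber, a zero of $j$ has order divisible by $3$ and a zero of $j-1$ has even order. Thus $j^{-1}\{0,1,\infty\}$ has at most $4+5+3=12$ points. As $\deg j=10$, the Riemann--Hurwitz formula forces equality and excludes further ramification.

After the base change \eqref{eq-cover}, the function $j$ has ramification exactly $3$ over $0$ and exactly $2$ over $1$. Therefore $\lambda$ is unramified and $D_1$ is modular.

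The triangulation $T_1$ is dual to the pull-back of the connected graph $j^{-1}[0,1]$. This graph has three trivalent vertices, one leaf, and faces of lengths $2,3,5$. Delete the pendant edge and suppress the resulting bivalent vertex. This gives a theta graph or a dumbbell. A dumbbell is impossible, since one of its two faces of length $1$ would be a face of the original graph. So the graph is a theta graph with a pendant edge. In particular, $a$ and $b$ are joined by a dual edge $e$.

Any two arcs in $\CC$ with the same ends are isotopic relative to their ends. Hence the preimage of $e$ is a hexagon with consecutive vertices $\infty,-1,0,\frac12,1,2$. Rename them $a_1,b_1,a_2,b_2,a_3,b_3$. Each side of the hexagon is a cyclic triple cover of the complement of $e$. It contains a central face $c_1c_2c_3$, and its remaining interior edges join $c_i$ to $b_{i-1},a_i,b_i$, with indices modulo $3$. This description gives flagness, (1), and the first assertion of (2).

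The monodromy of $D_0$ is a double transposition around $a$ and a transposition around $b$. They correspond to different partitions of the sheets into two pairs, because $a$ and $b$ are the ends of $e$. So the monodromy around $e$ is a $4$-cycle. The product of the transpositions at $c_1,c_2,c_3$ is conjugate to its cube or to the inverse of its cube, and is again a $4$-cycle. These three transpositions therefore form a connected graph on four letters, which is a tree.
\end{proof}

\subsection{Base change by Shabat polynomials}
\mbox{}

A \emph{Shabat polynomial} is a polynomial $f$ of degree at least $2$ whose critical values lie in $\{0,1\}$. The set $f^{-1}[0,1]$ is then a tree with vertex set $f^{-1}\{0,1\}$. Let $D_f$ be the pull-back of $D_1$ by $u=f/2$.

\begin{prop}\label{prop-adm}
The curve $D_f$ is admissible. Vertices that are adjacent in the tree of $f$ are adjacent in the triangulation $T$ of $D_f$. Vertices at distance at least $4$ in the tree are at distance at least $4$ in $T$.
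\end{prop}

\begin{proof}
The base change is branched only over the vertices $0,\frac12,\infty$, so $D_f$ is modular. The only edge of $T_1$ between these vertices joins $0$ and $\frac12$. It is isotopic to a segment, so its preimage is isotopic to the tree of $f$ relative to the vertices. This proves the claim on adjacency. By Lemma~\ref{lem-flag}, it also shows that $T$ is flag.

The odd vertices of $T$ span $2\deg f$ disjoint faces, each with the monodromy of Proposition~\ref{prop-seed}(2). Hence $D_f$ is irreducible, of genus $3\deg f-3\geq 3$.

Consider a cycle of length $2$ or $3$ in $\tilde T$ over the boundary of one of these faces. Label its edges by the sheets over the face. Consecutive labels are equal or are exchanged by the transposition at the common corner, and no corner occurs twice. Since the transpositions form a tree, all the labels are equal. Thus the cycle is the boundary of a face, and $\tilde T$ is flag by Lemma~\ref{lem-flag}.

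Finally, take a path of length at most $3$ in $T$ between vertices of the tree. By Proposition~\ref{prop-seed}(1), it does not pass over $\infty$. Cut it at the vertices of the tree. If a piece projects to a closed path in $T_1$, that path is a backtrack or bounds a face, and the piece is closed. Otherwise the piece projects to an arc in $\CC$ between $0$ and $\frac12$, so its ends are adjacent in the tree. The ends of the whole path are therefore at distance at most $3$ in the tree.
\end{proof}

\subsection{Markings and plane models}
\mbox{}

\begin{dfn}
A \emph{marking} of an admissible curve $D$ is a finite set of simple points, lying in distinct fibers of even type, each of which has \emph{color} $1$ or $2$. The \emph{partner} $v^*$ of a marked point $v$ is the other simple point of its fiber.
\end{dfn}

For an integer $N\geq2$, consider the coprime integers
\begin{equation}\label{eq-weights}
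m_1=N^2+1,\qquad m_2=N(m_1+1).
\end{equation}
Write $m_v=m_i$ if $v$ has color $i$. At each marked point $v$, perform $m_v$ successive elementary transformations, each centered on the branch of $D$ through $v$. Denote the resulting tetragonal curve by $D(N)$.

Choose coordinates $(x,w)$ at $v$ in which the fiber is $x=0$ and $D$ is $w=0$. Let $t_v$ and $z_v$ be the corresponding commuting meridians. After the transformations, $(x,w/x^{m_v})$ are coordinates along the new fiber, so its meridian is $t_vz_v^{m_v}$. Therefore
\begin{equation}\label{eq-pres}
G(D(N))=\pi_1(U)\big/\big\langle\!\big\langle\, t_F,\ t_vz_v^{m_v}\,\big\rangle\!\big\rangle ,
\end{equation}
where $v$ runs over the marked points and $t_F$ over the meridians of the unmarked singular fibers.

By the Zariski--van Kampen theorem (see \cite[Lemma~1.5]{No}), the group of a tetragonal curve is generated by the loops in one regular fiber. This remains true if a section is also removed.

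\begin{lema}\label{lem-plane}
Let $D$ be a geometrically irreducible tetragonal curve in a Hirzebruch surface over a number field $K$. There is a geometrically irreducible plane curve $\cC$ over $K$ such that $\pi_1(\PP^2\setminus\cC^\sigma)$ is a central extension of $G(D^\sigma)$ for every $\sigma:K\to\CC$. If $G(D^\sigma)$ is cyclic, so is $\pi_1(\PP^2\setminus\cC^\sigma)$.
\end{lema}

\begin{proof}
An elementary transformation at a point outside $D$ does not change the meridian of the fiber, and so it preserves the group. Using such transformations at general $K$-points, we reach $\PP^1\times\PP^1$. One more gives the first Hirzebruch surface, in which the curve has an ordinary quadruple point outside the negative section $E$. Contract $E$, and let $\cC$ be the image of the curve.

The kernel of $\pi_1(\PP^2\setminus\cC^\sigma)\to G(D^\sigma)$ is normally generated by a meridian of $E$. The braid monodromy around the quadruple point is the full twist. It acts on the group of a nearby fiber as conjugation by a meridian of $E$ or its inverse. So this meridian is central.

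A central extension of a cyclic group is abelian, and $H_1(\PP^2\setminus\cC^\sigma)$ is cyclic. This gives the last assertion.
\end{proof}

\section{Fundamental group of a marked curve}\label{sec-group}

In this section $D$ is a complex admissible curve with a marking.

\subsection{Adjacent marked points}
\mbox{}

\begin{prop}\label{prop-cyclic}
Assume that, for each color, two marked points of that color are joined by an edge of $\tilde T$. Then $G(D(N))$ is cyclic for every $N\geq 2$.
\end{prop}

\begin{proof}
Let $v,v'$ be the ends of such an edge, of color $i$. Over the edge, normalize the four points to be $\infty,0,\lambda,1$ with $0<\lambda<1$, where $\infty$ is the point on the edge itself. Since $\infty$ is simple at both ends, we may assume that $\lambda$ collides with $1$ at $v$ and with $0$ at $v'$.

Take a base point near $\infty$ in the upper half-plane. Let $z,g_0,g_1$ be meridians of $\infty,0,1$ joined to it through that half-plane. They generate the group of the fiber, and hence $G(D(N))$.

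The loops $z$ and $g_0$ stay away from the collision at $v$, so they commute with $t_v$. Likewise $z$ and $g_1$ commute with $t_{v'}$. By \eqref{eq-pres}, $t_v=z^{-m_i}=t_{v'}$. Hence $z^{m_i}$ is central.

All meridians of $D$ are conjugate, so $z^{m_1}$ and $z^{m_2}$ are central for every meridian $z$. As $m_1$ and $m_2$ are coprime, the meridians are central, and therefore equal.
\end{proof}

The rest of the section is devoted to the opposite situation.

\begin{thm}\label{thm-infinite}
Assume that the marked fibers are pairwise at distance at least $4$ in $T$. Then $G(D(N))$ contains a non-abelian free group for all large $N$.
\end{thm}

\subsection{A flat structure}
\mbox{}

Let $\cM$ be the moduli space of five distinct ordered points $(y_1,\dots,y_4,y)$ of $\PP^1$. The coordinates $1/(y_i-y)$ identify $\cM$ with the complement of six lines in $\PP(\CC^4/\CC(1,1,1,1))=\PP^2$. The lines correspond to the collisions $y_i=y_j$, and their four triple points to the collisions $y=y_i$.

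The orbifold $\PP^2$ with order $2$ along these lines is a quotient of $\CC^2$ by a crystallographic group~\cite{KTY}; see also~\cite{Pa1}. So it carries a flat metric. The group $S_4$ acts by isometries: its elements lift to affine maps normalizing the irreducible point group, so they are similarities, and they have finite order.

The angle around each line is $\pi$, and the lines are orthogonal at the double points. At a triple point the local group is the reflection group $G(4,2,2)$, which has center $\ZZ/4$ and projective image $(\ZZ/2)^2$. The link of a triple point is therefore a circle bundle over the sphere of cross-ratios, with fibers of length $\pi/2$. Each half-plane of that sphere is an \emph{octant}, that is, a triangle of curvature $4$ with right angles and sides of length $\pi/4$. Away from the vertices, the bundle is locally isometric to the Hopf fibration of the unit sphere $S^3$.

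Since $D$ is modular, $U\times_{B^\circ}\hat B^\circ\to\cM$ is an $S_4$-equivariant finite unramified cover. Hence $U$ and $\cM$ have the same universal cover, and $\Gamma=\pi_1(U)$ acts on it by isometries. Let $X$ be its metric completion. It is a piecewise Euclidean complex with finitely many $\Gamma$-orbits of cells. It is simply connected, because loops can be pushed off the added points.

Let $C_\infty$ be the Euclidean cone of infinite angle. The added points are of three kinds.

\begin{enumerate}
\item Points of \emph{lines}, where $X$ is locally $\CC\times C_\infty$. The pointwise stabilizer of a line $\ell$ in $\Gamma$ is generated by a rotation $t_\ell$. The line lies over a vertex of $T$, of some degree $k$, and turning by an angle $\pi$ around $\ell$ crosses two faces of $T$. So the angle of $t_\ell$ is a positive multiple of $k\pi/2\geq2\pi$. Each singular fiber of $Y$, with its points on $D$ removed, lifts to one orbit of lines. For these lines, $t_\ell$ is a meridian of the fiber.
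\item \emph{Nodes}, where two lines meet and $X$ is locally $C_\infty\times C_\infty$.
\item \emph{Apexes}, which lie over the triple points. One approaches an apex when $y$ approaches $D$. As $D$ is irreducible, the apexes form a single orbit.
\end{enumerate}

Fix an apex $o$ with stabilizer $V$, and let $\Lambda$ be the quotient of its link by $V$. Then $\Lambda$ is a circle bundle over $\tilde D$, with fibers of length $\pi/2$, and the faces of $\tilde T$ are octants. Indeed, it is obtained by pulling back the four links above by $\lambda$ and dividing by $S_4$. The only non-trivial stabilizers in the base occur at the simple points of odd fibers, and they act trivially on the circle.

The circle represents a meridian $z$ of $D$. Local fundamental groups of a line arrangement inject in the global one. So $V$ is the fundamental group of the complement in $\Lambda$ of the circles over the vertices. The meridians of these circles are the rotations $t_\ell$. A marked fiber accounts for exactly two of them, those over $v$ and $v^*$.

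\subsection{Closed geodesics in the link}
\mbox{}

From now on the hypothesis of Theorem~\ref{thm-infinite} is in force. Put $m=m_1m_2$ and $r_v=m/m_v$. Give $\tilde D$ an orbifold point of order $r_v$ at each partner $v^*$, and let $\Sigma$ be the universal cover of this orbifold. It is a plane triangulated by octants.

No two partners are adjacent, so $\Sigma$ is flag by Lemma~\ref{lem-flag}. By Gromov's lemma \cite[II.5.18]{BH}, it is $\mathrm{CAT}(4)$. Its \emph{marked vertices} are the lifts of the marked points.

\begin{lema}\label{lem-far}
Distinct marked vertices of $\Sigma$ are at distance at least $\pi$.
\end{lema}

\begin{proof}
An edge path of length at most $3$ between marked vertices projects to a closed path in $\tilde T$, whose other vertices are not partners. That path is a backtrack or bounds a face, so the original path is closed. Thus the combinatorial distance between distinct marked vertices is at least $4$.

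The combinatorial distance from a vertex extends to a $(4/\pi)$-Lipschitz function on $\Sigma$. On an octant where it is not constant, take an affine function of the distance to the corner whose value differs from the other two. The lemma follows.
\end{proof}

Let $\Lambda_1\cong\Sigma\times S^1$ be the pull-back of $\Lambda$ to $\Sigma$, and let $\Lambda_\infty\cong\Sigma\times\mathbb{R}$ be its universal cover. They are spherical cone manifolds with all cone angles at least $2\pi$. Such a space, when triangulated with finitely many shapes, is $\mathrm{CAT}(1)$ as soon as it has no closed local geodesic shorter than $2\pi$ \cite[II.5.4]{BH}.

The next two lemmas adapt the argument of Panov~\cite[\S3]{Pa2} for bundles over a sphere. Let $\gamma$ be a local geodesic of length $l$ in $\Lambda_1$ or $\Lambda_\infty$, not contained in a fiber. Where it crosses a singular fiber, its incoming and outgoing directions are at distance $\pi$ in the suspension of a circle. Together with the geometry of the Hopf fibration, this gives the following description \cite[Lemma~3.1]{Pa2}.

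The angle $\theta$ between $\gamma$ and the fibers is constant, and after reversing $\gamma$ we may assume $0<\theta\leq\pi/2$. The projection $\bar\gamma$ to $\Sigma$ has length $l\sin\theta$ and geodesic curvature $2\cot\theta$. At a vertex it leaves an angle of at least $\pi$ on both sides. Orient $\Sigma$ so that the unit $1$-form $\eta$ dual to the fibers satisfies $d\eta=-2\,d\mathrm{Area}$. Then $\bar\gamma$ bends to the left.

\begin{lema}\label{lem-loop}
If the two ends of $\bar\gamma$ coincide, then $l\geq\pi$.
\end{lema}

\begin{proof}
We use a theorem of Alexander and Bishop \cite[Theorem~1.1]{AB}. In a $\mathrm{CAT}(4)$ space, a loop with arc-chord curvature at most $k$ away from its base point is no shorter than the circle of curvature $k$ on the sphere of curvature $4$.

This applies to $\bar\gamma$ with $k=2\cot\theta$. Indeed, by the angle condition, short chords across a vertex are at least as long as the corresponding chords of that circle. The circle has length $\pi\sin\theta$.
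\end{proof}

\begin{lema}\label{lem-cat}
The space $\Lambda_\infty$ is $\mathrm{CAT}(1)$.
\end{lema}

\begin{proof}
Suppose that $\gamma$ is a closed local geodesic with $l<2\pi$. It is not contained in a fiber. By Lemma~\ref{lem-loop}, $\bar\gamma$ cannot be split into two loops. So it is a simple closed curve and bounds a disk, of area $A>0$.

If the disk lies on its left, Stokes' formula gives $l\cos\theta=\int_\gamma\eta=-2A$, which is impossible. If the disk lies on its right, it gives $l\cos\theta=2A$. In this case the Gauss--Bonnet formula gives $4A-2l\cos\theta\geq2\pi$, because interior cone angles are at least $2\pi$ and boundary angles are at least $\pi$. This is again a contradiction.
\end{proof}

We now build the link required by the relations \eqref{eq-pres}. Remove from $\Lambda_1$ the \emph{marked circles}, those over the marked vertices. The first homology of the complement is free on $z$ and the meridians $t_w$ of these circles. Define a homomorphism $\chi$ from it to $\ZZ/m$ by
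\[
\chi(z)=1,\qquad \chi(t_w)=-m_i\quad\text{if $w$ has color $i$}.
\]
Let $\Lambda_m\to\Lambda_1$ be the associated cyclic branched cover. Over a marked circle of color $i$ it has ramification index $m/m_i$, and the preimage is a circle of length $m_i\pi/2$.

\begin{prop}\label{prop-link}
For all large $N$, the space $\Lambda_m$ is $\mathrm{CAT}(1)$.
\end{prop}

\begin{proof}
All cone angles are at least $2\pi$. Suppose that $\gamma$ is a closed local geodesic shorter than $2\pi$. It is not contained in a fiber, since $m_i\geq5$. By Lemmas~\ref{lem-far} and~\ref{lem-loop}, it passes over the marked circles at most once. If it does so, take that point as its base point.

The image $\gamma_1$ of $\gamma$ in $\Lambda_1$ is a local geodesic except possibly at the base point. Let $\kappa\in\pi_1(\Lambda_1)=\ZZ$ be its class. A $\mathrm{CAT}(1)$ space has no non-constant geodesic loop shorter than $2\pi$, since its halves would be two geodesics shorter than $\pi$ with the same ends. Hence $\kappa\neq0$ by Lemma~\ref{lem-cat}.

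Choose a color $j$ whose circles $\gamma_1$ avoids, and let $i$ be the other color. In the complement of the circles of color $j$, the homology class of $\gamma_1$ is $\kappa z+\sum\omega_wt_w$. Put $\omega=\sum\omega_w$. The intermediate cover defined by $\chi\bmod m_i$ is unramified over this complement, and $\gamma_1$ lifts to a closed loop in it. Therefore
\begin{equation}\label{eq-cong}
\kappa\equiv\omega\, m_j\pmod{m_i}.
\end{equation}

We claim that $\kappa$ and $\omega$ are bounded independently of $N$. Triangulate $\Lambda_1$ by lifting a fixed geodesic triangulation of $\Lambda$ in which the circles over the vertices are subcomplexes. A local geodesic shorter than $2\pi$ consists of a bounded number of segments, each in one simplex. The bound depends only on the shapes of the simplices \cite[I.7.28]{BH}.

Let $\Lambda_0$ be the pull-back of $\Lambda$ to the ordinary universal cover of $\tilde D$. The map $\Lambda_1\to\Lambda_0$ sends $z$ to $z$ and is unramified along the marked circles, so it preserves $\kappa$ and $\omega$. The complex $\Lambda_0$ does not depend on $N$. It is locally finite, and $\pi_1(\tilde D)$ acts on it cocompactly and preserves colors. Up to this action, the image of $\gamma_1$ follows one of finitely many sequences of open simplices. This sequence determines $\kappa$ and $\omega$, which proves the claim.

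Thus $|\kappa|,|\omega|\leq N-1$ for large $N$. If $i=1$, then \eqref{eq-weights} and \eqref{eq-cong} give $\kappa\equiv\omega N\pmod{N^2+1}$. Since $|\kappa-\omega N|\leq N^2-1$, we get $\kappa=\omega N$. If $i=2$, then $|\kappa-\omega m_1|\leq(N-1)(m_1+1)<m_2$, so $\kappa=\omega m_1$. Both conclusions contradict $0<|\kappa|<N$.
\end{proof}

\subsection{An infinite quotient}
\mbox{}

We use the following developability theorem \cite[III.$\mathcal{C}$.4.17]{BH}. If a complex of groups over a piecewise Euclidean complex with finitely many shapes has non-positively curved local developments, then its local groups inject in its fundamental group.

\begin{proof}[Proof of Theorem~\ref{thm-infinite}]
For a line $\ell$ of $X$, put $r_\ell=r_v$ if $\ell$ is a lift of the fiber of a marked point $v$, and $r_\ell=1$ otherwise.

The character $\chi$ is invariant under the deck group of $\Lambda_1\to\Lambda$. So $\Lambda_m\to\Lambda$ is a regular branched cover, and corresponds to a normal subgroup $K_o\subset V$. It has three properties.
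\begin{itemize}
\item It contains $t_vz_v^{m_v}$ for every marked point $v$.
\item For every line $\ell$ through $o$, the order of $t_\ell$ in $V/K_o$ is $r_\ell$. Over $v$ this comes from $\chi$, and over $v^*$ from the orbifold structure.
\item The group $V/K_o$ surjects onto $\pi_1(\tilde D)$, so it contains a non-abelian free group.
\end{itemize}

Define a subgroup $K_p$ of the stabilizer $\Gamma_p$ for every $p\in X$. At an apex it is the corresponding conjugate of $K_o$. At any other point it is generated by the $t_\ell^{r_\ell}$ for the lines $\ell$ through $p$, of which there are at most two. This family is $\Gamma$-equivariant. Moreover $K_p\cap\Gamma_q=K_q$ for $q$ near $p$; at an apex this is the second property above.

Consider the complex of groups of the action of $\Gamma$ on a fine subdivision of $X$. Its fundamental group is $\Gamma$. By the preceding paragraph, replacing each $\Gamma_p$ by $\Gamma_p/K_p$ gives another complex of groups. Let $G$ be its fundamental group. There is a natural homomorphism $\rho:\Gamma\to G$ that kills every $K_p$.

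The local developments of the new complex are the quotients by $K_p$ of neighborhoods of $p$. Away from the apexes, they are open sets in products of two Euclidean cones with angles at least $2\pi$. At an apex we get the cone over $\Lambda_m$, which is $\mathrm{CAT}(0)$ for large $N$ by Proposition~\ref{prop-link}. Hence $V/K_o$ injects in $G$.

By \eqref{eq-pres}, $\rho$ factors through $G(D(N))$. Its image contains a non-abelian free group, and therefore so does $G(D(N))$.
\end{proof}

\begin{obs}\label{obs-finite}
The homomorphism $\rho$ has finite local monodromy: a small loop around a puncture of an algebraic curve in $U$ has an image of finite order. Indeed, blow up the four triple points to compactify $\cM$ with normal crossings. A power of the loop is then a product of powers of at most two commuting boundary meridians. Each of these meridians has a power in some $K_p$.
\end{obs}

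\section{Zariski pairs and Galois conjugation}\label{sec-galois}

\subsection{Trees with prescribed conjugates}
\mbox{}

The proof of the next result follows Belyi's algorithm~\cite{Be}, while keeping one interval away from the critical values. A similar precaution, for points, appears in Mochizuki's noncritical Belyi maps~\cite{Mo}.

\begin{prop}\label{prop-tree}
Let $K\subset L$ be totally imaginary number fields, let $\cS$ be a symmetric set of embeddings of $K$, and let $\nu\geq1$. There are a Shabat polynomial $f\in K[x]$ and elements $p_j,q_j\in L$, $1\leq j\leq\nu$, with $f(p_j)=0$ and $f(q_j)=1$, such that the following holds for every $\sigma:K\to\CC$.

As $\tau$ runs over the extensions of $\sigma$ to $L$, the numbers $\tau(p_j),\tau(q_j)$ are $2\nu[L:K]$ distinct vertices of the tree of $f^\sigma$. Moreover:
\begin{enumerate}
\item if $\sigma\in\cS$, then $\tau(p_j)$ and $\tau(q_j)$ are adjacent for all $\tau$ and $j$;
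\item if $\sigma\notin\cS$, then these vertices are pairwise at distance at least $4$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct $f$ as a composition $g_2\circ g_1\circ h$.

\emph{The polynomial $h$.} Put $n=2\nu[L:K]$. For every $\tau:L\to\CC$ and every $j$, choose $n$-th roots of unity $\zeta_{\tau,j}$ and $\zeta'_{\tau,j}$ as follows. Over an embedding $\sigma\notin\cS$, all $n$ of them are distinct. Over an embedding $\sigma\in\cS$, the $\zeta_{\tau,j}$ are distinct and $\zeta'_{\tau,j}=\zeta_{\tau,j}$. Since $K$ has no real embedding, the choices can be made compatibly with complex conjugation.

The field $L$ is dense in $L\otimes\mathbb{R}$. Choose $p_j,q_j\in L$ with $\tau(p_j)$ close to $\zeta_{\tau,j}$ and $\tau(q_j)$ close to $2\zeta'_{\tau,j}$ for all $\tau$. Let $h$ be the monic polynomial of degree $n$ with value $1$ at the $K$-conjugates of the $p_j$ and value $2^n$ at those of the $q_j$. By uniqueness, $h\in K[x]$, and every $h^\sigma$ is close to $x^n$.

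If the approximation is good enough, the critical values of all the $h^\sigma$ have modulus at most $1/6$. Also, the preimage of $I=[1,2^n]$ under $h^\sigma$ consists of $n$ disjoint arcs close to the segments $[\zeta,2\zeta]$. If $\sigma\in\cS$, one of these arcs joins $\tau(p_j)$ to $\tau(q_j)$. If $\sigma\notin\cS$, no arc joins two of our points.

\emph{The polynomial $g_1$.} Let $J$ be the set of critical values of all the $h^\sigma$, and put $R=1/6$. Then $J$ is stable under $\operatorname{Gal}(\overline\QQ/\QQ)$ and lies in the disk $|x|\leq R$, while $I\subset[6R,\infty)$.

Suppose that $J$ has $e>0$ irrational elements, so that $e\geq2$. Let $P\in\QQ[x]$ be the monic polynomial with these roots. Its critical points lie in the same disk, and $|P|\leq(2R)^e$ on that disk. On $I$ it is increasing, and at least $(5R)^e\geq6(2R)^e$.

Replace $I$ by $P(I)$, $R$ by $(2R)^e$, and $J$ by the union of $P(J)$ with the critical values of $P$. The properties above persist, and the new $J$ has fewer than $e$ irrational elements. Iterating, we get $g_1\in\QQ[x]$ that maps $I$ increasingly onto an interval $I'\subset[6R',\infty)$ with rational ends. The critical values of all the conjugates of $H=g_1\circ h$ lie in a finite set $J'\subset\QQ\cap[-R',R']$, where $R'\in\QQ$.

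\emph{The polynomial $g_2$.} Let $x_1<\dots<x_e$ be the elements of $J'\cup\{2R'\}\cup\partial I'$, so that $I'=[x_{e-1},x_e]$. Choose positive integers $\alpha,\beta$ with $\alpha/\beta=(x_2-x_1)/(x_e-x_2)$, and put
\[
Q(x)=-(x-x_1)^\alpha(x_e-x)^\beta .
\]
The critical points of $Q$ are among $x_1,x_2,x_e$. It satisfies $Q(x_1)=Q(x_e)$, decreases on $[x_1,x_2]$ and increases on $[x_2,x_e]$. So it maps our $e$ points to $e-1$ points, their convex hull to the new convex hull, and the last interval increasingly onto the new last interval.

Repeat this until two points remain, and normalize them to $0$ and $1$. We obtain a Shabat polynomial $g_2\in\QQ[x]$. Its tree contains $[x_1,x_e]$, every $x_i$ is a vertex, and $I'$ is an edge mapped increasingly onto $[0,1]$. Because of the vertex $2R'$, the sets $J'$ and $\partial I'$ are at distance at least $2$ in this tree.

Now $f=g_2\circ H$ is a Shabat polynomial. The map $H^\sigma$ sends the tree of $f^\sigma$ to the tree of $g_2$, edges to edges. The arcs found in the first step are edges over $I'$, which proves (1).

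Let $\sigma\notin\cS$, and take the reduced path between two of our vertices. Suppose that it contains no critical point of $H^\sigma$. Its image is then a reduced path with both ends in $\partial I'$, so it is a single edge over $I'$. That edge is one of the arcs of the first step, which is excluded. So the image meets $J'$, and the path has length at least $4$.
\end{proof}

\subsection{Arithmetic Zariski pairs}
\mbox{}

\begin{thm}\label{thm-main}
Let $K$ be a number field containing $\sqrt{-1}$, and let $\cS$ be a symmetric set of embeddings $K\to\CC$. There is a geometrically irreducible curve $\cC\subset\PP^2$, defined over $K$, such that:
\begin{enumerate}
\item for $\sigma\in\cS$, the group $\pi_1(\PP^2\setminus\cC^\sigma)$ is cyclic of order $\deg\cC$;
\item for $\sigma\notin\cS$, it contains a non-abelian free group.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a finite extension $L$ of $K$ over which the simple points of $D_1$ above $u=0$ and $u=\frac12$ are rational. There are eight triples $(\alpha_j,\beta_j,i_j)$ formed by a simple point over $0$, a simple point over $\frac12$, and a color.

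Apply Proposition~\ref{prop-tree} with $\nu=8$, and put $D=D_f$. Mark the points $(p_j,\alpha_j)$ and $(q_j,\beta_j)$ of $D$, and all their $K$-conjugates, with the color $i_j$. They are simple points in distinct fibers of even type. The curve and the marking are defined over $K$, and hence so is $D(N)$. By Proposition~\ref{prop-adm}, every $D^\sigma$ is admissible.

Let $\sigma\in\cS$, and extend it to $\tau:L\to\CC$. Over the edge between $0$ and $\frac12$, exactly one sheet of $D_1^\sigma$ takes part in neither collision. It joins two simple points. For each color, they are $\tau(\alpha_j)$ and $\tau(\beta_j)$ for some $j$ of that color. Pull this sheet back to the edge between $\tau(p_j)$ and $\tau(q_j)$. We get an edge of $\tilde T$ joining two marked points of that color. By Proposition~\ref{prop-cyclic}, $G(D(N)^\sigma)$ is cyclic.

Let $\sigma\notin\cS$. By Propositions~\ref{prop-tree} and~\ref{prop-adm}, the marked fibers are pairwise at distance at least $4$. Fix $N$ so large that Theorem~\ref{thm-infinite} applies to all these finitely many embeddings. Lemma~\ref{lem-plane}, applied to $D(N)$, gives the curve $\cC$.
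\end{proof}

\begin{cor}\label{cor-galois}
Let $\gamma\in\operatorname{Gal}(\overline\QQ/\QQ)$ be different from the identity and from complex conjugation. There is an irreducible plane curve $\cC$ over $\overline\QQ$ such that $\pi_1(\PP^2\setminus\cC)$ is cyclic and $\pi_1(\PP^2\setminus\cC^\gamma)$ contains a non-abelian free group.
\end{cor}

\begin{proof}
Choose a number field $K\subset\overline\QQ$ containing $\sqrt{-1}$ on which $\gamma$ differs from both the inclusion and its complex conjugate. Let $\cS$ consist of these two embeddings.
\end{proof}

\begin{obs}
The groups of conjugate curves have isomorphic profinite completions. So the second group in Corollary~\ref{cor-galois} has only cyclic finite quotients, and it is not residually finite. No invariant of its finite covers can detect that it is non-abelian.
\end{obs}

\subsection{Arbitrary number fields and projective surfaces}
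\mbox{}

\begin{thm}\label{thm-all}
Let $K$ be any number field, and let $\cS$ be a symmetric set of embeddings $K\to\CC$.
\begin{enumerate}
\item There is a plane curve $\cC$ over $K$, with at most two geometric components, such that $\pi_1(\PP^2\setminus\cC^\sigma)$ is abelian if and only if $\sigma\in\cS$.
\item There is a smooth, geometrically connected, projective surface $Z$ over $K$ such that $Z^\sigma$ is simply connected if and only if $\sigma\in\cS$.
\end{enumerate}
In both cases, the group contains a non-abelian free group for $\sigma\notin\cS$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm-main} to $K'=K(\sqrt{-1})$ and the set $\cS'$ of embeddings that restrict to an element of $\cS$. Let $F(x_0,x_1,x_2)$ be a reduced equation of the resulting curve.

(1) We may assume $K'\neq K$. The norm of $F(\xi+\sqrt{-1}\,\xi')$ is a form over $K$ in the six variables $\xi,\xi'$. If $\tau_1,\tau_2$ extend $\sigma$, it becomes $F^{\tau_1}(x)F^{\tau_2}(x')$ after a linear change of coordinates.

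The complement of its zero set in $\CC^6$ is a product of two $\CC^*$-bundles over the two curve complements. For $\sigma\in\cS$, each factor has an abelian group, being a central extension of a cyclic one. So the complement in $\PP^5$ has an abelian group. For every $\sigma$, this last group surjects onto both curve groups. By Zariski's hyperplane section theorem, a general plane section over $K$ is the required curve.

(2) The smooth affine surface $\Phi=\{F=1\}$ is the maximal abelian cover of the curve complement. Choose a smooth projective compactification $W$ of $\Phi$ over $K'$ with simple normal crossing boundary. By Remark~\ref{obs-finite}, there is an integer $e$ such that, for every $\tau\notin\cS'$, the homomorphism $\rho$ kills the $e$-th powers of all boundary meridians.

Let $\mathcal W$ be the orbifold $W$ with order $e$ along each boundary component. Its fundamental group is the quotient of $\pi_1(\Phi^\tau)$ by these powers. So it is trivial for $\tau\in\cS'$, and contains a non-abelian free group otherwise.

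We pass from $\mathcal W$ to a variety by a standard device; compare~\cite{KV}. Consider the projective bundle $\PP(T_{\mathcal W}^{\oplus3}\oplus\mathcal O^{\oplus3})$. It has the same fundamental group as $\mathcal W$. Its coarse space is projective, since a power of $\mathcal O(1)$ descends to a bundle that is ample relative to $W$.

Stabilizers act faithfully on $T_{\mathcal W}$, so the points of the bundle with non-trivial stabilizer form a set of codimension at least $3$. Removing this set gives a smooth quasi-projective variety with the same fundamental group. A general two-dimensional linear section over $K'$ misses the removed set, so it is a smooth projective surface. By the Lefschetz theorem for general linear sections of smooth quasi-projective varieties \cite[II.5.1]{GM}, it has the fundamental group of $\mathcal W$ at every embedding.

The Weil restriction of this surface to $K$ is, at $\sigma$, the product of its conjugates at the embeddings over $\sigma$. A general two-dimensional linear section of it over $K$ is the surface $Z$.
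\end{proof}

As in Corollary~\ref{cor-galois}, it follows that only the identity and complex conjugation preserve the simple connectivity of all smooth projective surfaces over $\overline\QQ$.

\subsection{Last comments}
\mbox{}

The number $\sqrt{-1}$ enters the construction through the choice of one of two conjugate nodes in the definition of $D_1$. We do not know whether the curve in Theorem~\ref{thm-all}(1) can always be taken geometrically irreducible.

Our curves have very large degree and complicated singularities. It would be interesting to find the least degree in which the commutativity of the group fails to be Galois invariant, and to decide whether this can happen for curves with only nodes and cusps.

\end{document}
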